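\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\bfseries Propagation of chaos for three-dimensional Coulomb particles\\ without cutoff or diffusion in a generic magnetic field}
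\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson equation with a uniform magnetic field from Newton's equations for point charges. The Coulomb repulsion is exact and the particles receive no Brownian forcing. The magnetic field is a continuous function of time, the same for all particles and all $N$. It is obtained by adding an arbitrarily small random series to any prescribed field. The marginals converge in total variation, in mean over the field, on a time interval independent of $N$ and of the size of the series. The data need not be close to equilibrium. If the field vanishes like a small power of $N$, the limit is the ordinary Vlasov--Poisson equation. The proof keeps the likelihood ratio between the particle law and the product law below a small power of $N$, by writing its logarithm as a sum over short time windows which the field decorrelates. The case of an identically zero field remains open.
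\end{abstract}

\section{Introduction}

A large system of point charges is expected to follow the Vlasov--Poisson equation. In three dimensions, the known proofs modify the force at short distances, give each particle its own Brownian motion, or require special data. We prove the statement for the exact force and without diffusion, when the charges move in a generic uniform magnetic field, however weak.

\subsection{Model and main results}

Let $K(x)=x/|x|^3$ on $\R^3$ and let $B\in C([0,1];\R^3)$. The particles $z_i=(x_i,v_i)\in\R^6$ obey
\begin{equation}\label{eq:newton}
 \dot x_i=v_i,\qquad
 \dot v_i=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j)+v_i\times B(t),\qquad 1\le i\le N.
\end{equation}
The energy is conserved and the force is repulsive. Hence the flow exists on $[0,1]$ for all configurations with distinct positions. It preserves Lebesgue measure. The limiting equation is
\begin{equation}\label{eq:vlasov}
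 \partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf=0,\qquad
 E=K*\rho,\quad \rho=\int f\dd v,\quad f|_{t=0}=f_0.
\end{equation}

Let $\varphi(t)=\max\{0,1-|2t-1|\}$. Let $\xi_{m,k}$ be independent vectors in $\R^3$ with a common radial $C^1$ density, fixed throughout and supported in the unit ball. Given a continuous field $B_0$, an exponent $H>0$ and an amplitude $0<\nu\le1$, we take
\begin{equation}\label{eq:field}
 B(t)=B_0(t)+\nu\sum_{m\ge0}2^{-mH}\sum_{0\le k<2^m}\xi_{m,k}\,\varphi(2^mt-k).
\end{equation}
Every realization is continuous and satisfies $\|B-B_0\|_\infty\le\nu/(1-2^{-H})$.

\begin{assumption}[Data]\label{ass}
The function $f_0$ is a positive probability density with $\log f_0\in C^2(\R^6)$. For some $A\ge1$,
\[
 |\nabla\log f_0|+|\nabla^2\log f_0|\le A,\qquad f_0(z)\le Ae^{-|z|/A},\qquad \|B_0\|_\infty\le A.
\]
\end{assumption}

By Proposition~\ref{prop:vlasov}, there is $T_0>0$ such that \eqref{eq:vlasov} has a regular solution $f$ on $[0,T_0]$ for every realization of $B$. The initial configuration $Z(0)=(z_1(0),\dots,z_N(0))$ is independent of $B$ and has a symmetric density $F_N(0)$. For a given $B$, we denote by $F_N(t)$ the law of $Z(t)$ and by $F_{N,k}(t)$ its $k$-particle marginal. The symbols $\Pp$ and $\E$ refer to both $Z(0)$ and $B$. The total variation norm of a density is its $L^1$ norm.

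\begin{theorem}[Propagation of chaos]\label{thm:main}
Let $0<H<1/4$ and let Assumption~\ref{ass} hold. There are $T,\delta,C>0$, depending only on $A$ and $H$, with the following property. Suppose that
\begin{equation}\label{eq:hyp}
 N\ge2,\qquad N^{-\delta}\le\nu\le1,\qquad F_N(0)\le N^{\delta/8}f_0^{\otimes N}.
\end{equation}
Then, for $1\le k\le N$,
\begin{equation}\label{eq:main}
 \E\sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}
 \le C\left(\frac1{\log N}+\sqrt{\frac{k\log N}{N}}\right).
\end{equation}
Moreover, for $t\le T$ and every measurable $g$ with $|g|\le1$,
\begin{equation}\label{eq:emp}
 \Pp\left(\Big|\frac1N\sum_{i=1}^Ng(z_i(t))-\int gf_t\Big|>\sqrt{\frac{2\log N}{N}}\right)\le\frac C{\log N}.
\end{equation}
\end{theorem}

The condition on $F_N(0)$ allows the product law and its conditioning on any symmetric event of probability at least $N^{-\delta/8}$.

\subsection{Fixed fields and the Vlasov--Poisson equation}

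For a fixed amplitude $\nu$, the field does not depend on $N$, and we obtain a statement about deterministic dynamics.

\begin{corollary}[Almost every field]\label{cor:ae}
In the setting of Theorem~\ref{thm:main}, fix $0<\nu\le1$ and take $F_N(0)=f_0^{\otimes N}$. For almost every field \eqref{eq:field} there is a set $\mathcal N$ of integers, of logarithmic density one, such that for every $k$
\[
 \sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}\longrightarrow0\qquad(N\to\infty,\ N\in\mathcal N).
\]
In particular, every continuous field $B_0$ with $\|B_0\|_\infty\le A$ is a uniform limit of fields with this property.
\end{corollary}

\begin{corollary}[Vanishing field]\label{cor:vp}
Take $B_0=0$ and $\nu=N^{-\delta}$ in Theorem~\ref{thm:main}. Let $\bar f$ solve the Vlasov--Poisson equation, that is, \eqref{eq:vlasov} with $B=0$. Then
\[
 \E\sup_{0\le t\le T}\|F_{N,k}(t)-\bar f_t^{\otimes k}\|_{\TV}\le C\left(\frac1{\log N}+kN^{-\delta}\right).
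\]
\end{corollary}

\begin{remark}[What is not proved]
We do not treat $B\equiv0$ or any other single prescribed field. We also do not treat long times or the attractive force. The proof uses the randomness of $B$ in an essential way. This randomness is a single path in $\R^3$, shared by all particles. For each realization the energy and the entropy of $F_N$ are conserved, and there is no smoothing.
\end{remark}

\subsection{Relation to previous work}

With an independent Brownian force on each particle, Bresch, Jabin and Soler \cite{BJS} introduced weighted estimates for the BBGKY hierarchy. Feng and Wang \cite{FW} used them to reach the three-dimensional Coulomb force for short times. Jiang and Wu \cite{JW1}, whose paper is our starting point, obtained a rate in total variation, and later extended it to arbitrary finite times \cite{JW2}. Nam and Nguyen \cite{NN} treated forces below the Coulomb singularity in three dimensions, with a diffusion that vanishes as $N\to\infty$. These arguments all rely on dissipation in the $3N$ velocity variables.

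Without diffusion, Hauray and Jabin \cite{HJ} treated forces less singular than $|x|^{-1}$, and Bresch, Duerinckx and Jabin \cite{BDJ} treated square integrable forces. Duerinckx and Jabin \cite{DJ2} derived the two-dimensional Vlasov--Poisson equation. For the three-dimensional Coulomb force, the limit is known with a cutoff at distance $N^{-1/3+\epsilon}$ \cite{LP} or $N^{-5/12+\epsilon}$ \cite{FP}. Without cutoff it is known for monokinetic data \cite[Appendix]{S}, and at the linearized level near Gibbs equilibrium \cite{DJ1}. To our knowledge, Theorem~\ref{thm:main} is the first nonlinear result for kinetic data that has neither cutoff nor diffusion and holds on a time interval independent of $N$.

Several of our ideas have precedents. The functional $\Sigma$ below is the entropy production used by Jabin and Wang \cite{JaW}. Integrating the singular force along characteristics is central in \cite{HJ,DJ2,NN}. A noise shared by all particles was shown to prevent collapse for a fixed number of vortices or charges in \cite{FGP,DFV}. Coghi and Flandoli \cite{CF} proved propagation of chaos with such a noise for Lipschitz interactions. Regularization by a generic continuous path is studied in \cite{CG,GG}. Our decomposition into windows with small conditional means is in the spirit of stochastic sewing \cite{Le}.

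\subsection{Outline of the proof}

Let $R_t$ be the logarithm of $F_N(t)/f_t^{\otimes N}$ along the particle trajectory. We show that $R_t<\frac\delta2\log N$ on $[0,T]$ with high probability. There are four steps.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Stopping.} Until this bound fails, expectations at a single time are at most $N^{\delta/2}$ times those under the product law. So we may discard every term that is polynomially small under that law (Section~\ref{sec:stop}).

\item \emph{Comparison with the mean-field flow.} We split the force into finitely many ranges of distances and give each range a time step $\tau$. In a window of length comparable to $\tau$, the increment of $R$ is predicted from the configuration one step earlier. The three-particle error at distance $a$ is essentially $\tau^{5/3}a^{-2/3}$, which is small if $a\gg\tau^{5/2}$ (Section~\ref{sec:comp}).

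\item \emph{Averaging over the field.} During the extra step, one coefficient of \eqref{eq:field} moves the impact parameters by $\nu\tau^{2+H}$. This decorrelates the windows if $a\ll\nu\tau^{9/4+H}$ (Section~\ref{sec:field}). The two conditions on $a$ are compatible when $H<1/4$.

\item \emph{Close encounters.} The recoil within a pair contributes $O(T\log N)$. This is the Coulomb logarithm, and it forces $T$ to be small. Here the factor $N^{\delta/2}$ cannot be afforded. We remove it by averaging the angular momentum of the pair over the field (Section~\ref{sec:close}).
\end{enumerate}
Section~\ref{sec:proof} concludes the proof. Appendix~\ref{app} constructs the limiting solution.

\section{The likelihood ratio and estimates under the product law}\label{sec:stop}

We write $\Lambda=\log N$ and take $T\le T_0/2$. The constants denoted by $C$ or implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $A$, $H$ and $\delta$. They do not depend on $N$, $T$, $\nu$ or the realization of $B$. We assume that $N$ is large, depending also on $T$.

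We shall meet finitely many bounds of the form $N^{-c+C'\delta}\Lambda^{C'}$, where $c,C'>0$ depend only on $H$. We choose $\delta$ so small that each of them is at most $N^{-2\delta}$. The time $T$ is chosen last.

For fixed $B$, the brackets $\av\cdot$ and the norms $\|\cdot\|_p$ refer to independent variables with density $f_t$, at the time $t$ under consideration. For a symmetric kernel $g(z,z')$ we set
\[
 \av g'(z)=\int g(z,z')f_t(z')\dd z',\qquad
 \Pi g=g-\av g'(z)-\av g'(z')+\av g,\qquad
 U[g]=\sum_{i<j}g(z_i,z_j).
\]
We write $\|g\|_{\op}$ for the norm of the associated integral operator on $L^2(f_t)$. A kernel is \emph{centered} if its mean in each variable is zero. Bounds on $\av g'$ are uniform in $z$.

\subsection{Stopping}

Put $\psi_t=\nabla_v\log f_t$ and $\bar K(x,x')=K(x-x')-E_t(x)$. Define
\[
 R_t=\log\frac{F_N(0,Z(0))}{f_t^{\otimes N}(Z(t))},\qquad
 \theta=T\wedge\inf\{t:R_t\ge\tfrac\delta2\Lambda\}.
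\]
By \eqref{eq:hyp}, $R_0\le\delta\Lambda/8$. Equations \eqref{eq:newton} and \eqref{eq:vlasov} give $\dot R=-\Sigma$, where
\begin{equation}\label{eq:Sigma}
 \Sigma=\frac1{N-1}\sum_{i\ne j}\bar K(x_i,x_j)\cdot\psi_t(z_i)=\frac{U[\Pi S]}{N-1},\qquad
 S=K(x-x')\cdot(\psi_t(z)-\psi_t(z')).
\end{equation}
The second equality uses $\int\psi_tf_t\dd v=0$ and the oddness of $K$.

\begin{lemma}\label{lem:dom}
Let $t\le T$ and let $G\ge0$ be a function on $\R^{6N}$, which may depend on the whole field $B$. Then
\[
 \E[\ind_{t\le\theta}\,G(Z(t))\mid B]\le N^{\delta/2}\av G.
\]
\end{lemma}

\begin{proof}
On $\{t\le\theta\}$ we have $F_N(0,Z(0))\le N^{\delta/2}f_t^{\otimes N}(Z(t))$. The change of variables $Z(0)\mapsto Z(t)$ preserves volume.
\end{proof}

We call a random variable $W$ \emph{negligible} if $\E|W|\lesssim N^{-\delta/2}$. By Lemma~\ref{lem:dom}, $\int_0^\theta|G_t(Z(t))|\dd t$ is negligible whenever $\int_0^T\|G_t\|_1\dd t\lesssim N^{-\delta}$ uniformly in $B$. We call $W$ \emph{small} if it is the sum of a negligible variable and a variable with second moment $O(\Lambda)$. A small variable satisfies
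\begin{equation}\label{eq:small}
 \Pp(|W|>\delta\Lambda/8)\lesssim1/\Lambda.
\end{equation}

\subsection{Sums over pairs and triples}

The von Bahr--Esseen inequality \cite{vBE} states that $\|\sum_iY_i\|_p^p\le2\sum_i\|Y_i\|_p^p$ for martingale differences and $1\le p\le2$. Order the indices and apply it once in each variable. For a centered kernel of $j\le3$ variables this gives
\begin{equation}\label{eq:vbe}
 \Big\|\sum_{i_1,\dots,i_j\text{ distinct}}g(z_{i_1},\dots,z_{i_j})\Big\|_p\lesssim N^{j/p}\|g\|_p,\qquad1\le p\le2.
\end{equation}
Separating $\Pi g$ from the one-variable terms, we get for any symmetric $g$
\begin{equation}\label{eq:var}
 \|U[g]-\av{U[g]}\|_p\lesssim N^{2/p}\|g\|_p+N^{1+1/p}\|\av g'\|_p.
\end{equation}
Let $p_*=3/(2+\delta)<3/2$. Then $\sup_x\|\bar K(x,\cdot)\|_{p_*}\lesssim1$. By \eqref{eq:vbe}, conditionally on $z_i$ and $z_j$,
\begin{equation}\label{eq:Delta}
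 \Delta_{ij}:=\frac1{N-1}\sum_{j'\ne i,j}\bar K(x_i,x_{j'})
 \quad\text{satisfies}\quad\|\Delta_{ij}\|_1\lesssim N^{-1/3+\delta}.
\end{equation}

We also use the inequality of Gin\'e, Lata\l a and Zinn \cite{GLZ}, in the form of \cite[Theorem~3.4.8]{GN}. There is a universal $C$ such that, for every bounded, symmetric, centered kernel $h$ and every $x>0$,
\begin{equation}\label{eq:glz}
 \av{\ind_{|U[h]|>x}}\le C\exp\left(-\frac1C\min\left\{
 \frac{x^2}{N^2\|h\|_2^2},\ \frac x{N\|h\|_{\op}},\
 \Big(\frac{x^2}{N\|\av{h^2}'\|_\infty}\Big)^{1/3},\ \Big(\frac x{\|h\|_\infty}\Big)^{1/2}\right\}\right).
\end{equation}

\subsection{Pairs of characteristics}

Let $\Theta_{s,t}$ be the characteristic flow of \eqref{eq:vlasov} from time $t$ to time $s$. It carries $f_t$ to $f_s$. Consider the two characteristics that pass through $z$ and $z'$ at time $t$. Let $y_s$ and $u_s$ be the differences of their positions and velocities at time $s$, and set
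\[
 n_s=|y_s|+|u_s|,\qquad\Psi_s=\psi_s(\Theta_{s,t}z)-\psi_s(\Theta_{s,t}z').
\]
We omit the subscript when $s=t$. Since $|\dot u_s|\lesssim n_s$, we may decrease $T_0$ so that, with $\sigma=s-t$,
\begin{equation}\label{eq:pair}
 n_s\asymp n,\qquad|u_s-u|\lesssim|\sigma|n,\qquad|y_s-y-\sigma u|\lesssim\sigma^2n,\qquad|\sigma|n\lesssim|y|+|y_s|.
\end{equation}
The derivative in $v$ of the position of $\Theta_{s,t}z$ is $\sigma\,\mathrm{Id}+O(\sigma^2)$. Along a characteristic, the time derivative of $\psi$ is $-\nabla_x\log f-B\times\psi$, which is bounded and Lipschitz. Hence
\begin{equation}\label{eq:Psi}
 |\Psi_s|+|\dot\Psi_s|\lesssim\min(1,n).
\end{equation}

The letters $a$ and $a'$ denote numbers in $\{1,\frac12,\frac14,\dots\}$. Set $q_a(y)=a^{-2}\ind_{|y|\le2a}$ for $a<1$, and $q_1=1$.

\begin{lemma}\label{lem:pair}
We have $\av{q_a(y_s)}'\lesssim a$ and
\begin{equation}\label{eq:cross}
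 \int_0^{T_0}q_a(y_s)\dd s\lesssim\frac1{an}\quad(a<1),\qquad
 \int_0^{T_0}q_a(y_s)|\Psi_s|\dd s\lesssim\frac1a\quad(a\le1).
\end{equation}
Moreover,
\begin{equation}\label{eq:schur}
 \int_0^{2T}\!\!\int_0^{2T}\av{q_{a'}(y_t)q_a(y_s)}\dd s\dd t\lesssim T\min\Big(\frac a{a'},\frac{a'}a\Big).
\end{equation}
If $a,a'<1$, inserting $\ind_{n_t\le\upsilon}$ on the left multiplies the bound by $\upsilon^2$.
\end{lemma}

\begin{proof}
The first bound holds because $\rho_s$ is bounded. The first bound in \eqref{eq:cross} is trivial if $n\lesssim a$. Otherwise, by the last inequality in \eqref{eq:pair}, any two times at which $|y_s|\le2a$ differ by $O(a/n)$. The second bound then follows from \eqref{eq:Psi}.

For \eqref{eq:schur} we may assume $a'\le a$, since $n_s\asymp n_t$ and the flow transports $f$. If $a=1$, the first bound suffices. If $a<1$, integrate in $s$ by \eqref{eq:cross} and use
\[
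 \av{q_{a'}(y)|u|^{-1}\ind_{|u|\le\upsilon}}\lesssim a'\min(1,\upsilon^2).\qedhere
\]
\end{proof}

\section{Comparison with the mean-field flow}\label{sec:comp}

\subsection{Scales and windows}

Fix exponents with $\frac94+H<\alpha_2<\alpha_1<\frac52$. Choose an integer $J$ so large that the numbers
\[
 \beta_l=0.35\,(\alpha_2/\alpha_1)^{J-l},\qquad1\le l\le J,
\]
satisfy $\alpha_2\beta_1\le1/20$. Let $\tau_l$ be the power of $2$ in $(N^{-\beta_l}/2,N^{-\beta_l}]$. Put $r_l=N^{-\alpha_2\beta_l}$ for $1\le l\le J$, and put $r_0=1$, $r_{J+1}=1/N$, $\tau_0=T$. \emph{Block} $l$ consists of the scales $a$ with $r_{l+1}<a\le r_l$. By construction,
\begin{equation}\label{eq:scales}
 r_1\ge N^{-1/20},\qquad r_l\asymp\tau_l^{\alpha_2}\ \ (1\le l\le J),\qquad
 r_{l+1}\asymp\tau_l^{\alpha_1}\ \ (1\le l<J),\qquad\tau_J\asymp N^{-0.35}.
\end{equation}

With a smooth radial partition of unity, write $K=K_<+\sum_{a>1/N}K_a$. Each piece is odd, and
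\[
 |K_a|+a|\nabla K_a|\lesssim q_a,\qquad|K_<(y)|\le|y|^{-2}\ind_{|y|\le2/N}.
\]
Replacing $K$ by these pieces in \eqref{eq:Sigma} gives $\Sigma=\Sigma_<+\sum_a\Sigma_a$.

Block $0$ has a single window, with starting time $0$ and weight $\chi=\ind_{[0,T]}$. For the other blocks, fix a smooth function $\chi_*\ge0$, supported in $[1,3]$, whose integer translates sum to one. In block $l\ge1$, \emph{window} $k\ge-2$ has starting time $t_k=\max(k,0)\tau_l$ and weight $\chi(s)=\chi_*(s/\tau_l-k)$. It is \emph{active} on $[t_k,(k+3)\tau_l]$. In each block the weights sum to one on $[0,T]$, and boundedly many windows are active at any time.

\subsection{Correctors}

Fix a window and write $\tau=\tau_l$. For $t\ge t_k$, define
\[
 g^a_t(z,z')=\frac1{N-1}\int_t^\infty\chi(s)K_a(y_s)\cdot\Psi_s\dd s,\qquad
 g_t=\sum_{a\text{ in block }l}g_t^a,\qquad h_t=\Pi g_t,\qquad V_t=U[h_t].
\]
We have
\[
 |\nabla_vg^a|\lesssim\frac1N\int\chi(s)\Big(\frac\tau a|\Psi_s|+1\Big)q_a(y_s)\dd s.
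\]
Thus Lemma~\ref{lem:pair} gives
\begin{equation}\label{eq:g}
 |g^a|\lesssim\frac1{Na},\qquad\av{|g^a|}'\lesssim\frac{\tau a}N,\qquad
 |\nabla_vg^a|\lesssim\frac\tau{Na^2},\qquad\av{|\nabla_vg^a|}'\lesssim\frac{\tau(\tau+a)}N.
\end{equation}
For $a\le a'$, the first two bounds give $\av{|g^ag^{a'}|}'\lesssim\tau N^{-2}a/a'$. Summing over scales, and using Schur's test for the last bound, we get
\begin{equation}\label{eq:h}
 |h-g|\lesssim\frac{\tau r_l}N,\qquad\av{h^2}'\lesssim\frac{\tau\Lambda}{N^2},\qquad\|h\|_{\op}\lesssim\frac{\tau r_l}N.
\end{equation}

Since $\Theta_{s,t}$ carries $f_t$ to $f_s$, centering commutes with transport by $\Theta$. Differentiating along \eqref{eq:newton} therefore gives
\[
 \frac{\mathrm d}{\mathrm dt}V_t(Z(t))=-\chi(t)\sum_{a\text{ in block }l}\Sigma_a+\cC_t+\cD_t,
\]
where
\[
 \cC_t=\frac1{N-1}\sum_{i,j,j'\text{ distinct}}\bar K(x_i,x_{j'})\cdot\nabla_vh_t(z_i,z_j),\qquad
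 \cD_t=\frac1{N-1}\sum_{i\ne j}\bar K(x_i,x_j)\cdot\nabla_vh_t(z_i,z_j).
\]
The quantities $V$, $\cC$ and $\cD$ vanish once the window is no longer active. Set $X=V_{t_k}(Z(t_k))$. Summing over all blocks and windows yields the decomposition
\begin{equation}\label{eq:decomp}
 R_0-R_\theta=\int_0^\theta\Sigma_<\dd t
 +\sum_{\text{windows}}\ind_{t_k\le\theta}\Big(X-V_\theta(Z(\theta))+\int_{t_k}^\theta(\cC_t+\cD_t)\dd t\Big).
\end{equation}

\begin{lemma}\label{lem:V}
The variable $|X|$ of block $0$, and the sum of $\ind_{t_k\le\theta}|V_\theta(Z(\theta))|$ over all windows, are at most $C\sqrt T\Lambda$ plus a negligible variable.
\end{lemma}

\begin{proof}
Let $x=C\sqrt T\Lambda$ with $C$ large. We claim that, in every window and at every time,
\begin{equation}\label{eq:tail}
 \av{\ind_{|V_t|>x}}\le N^{-25}.
\end{equation}
In block $0$ this follows from \eqref{eq:glz}, \eqref{eq:h} and $\|h\|_\infty\lesssim N^{-0.95}$. In the other blocks, \eqref{eq:glz} shows that the scales $a\ge N^{-0.9}$ contribute at most $1$, outside a set of probability $\exp(-N^c)$.

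The remaining scales belong to block $J$. Their sum $g^\flat$ satisfies $|g^\flat|\le C_0$ and $\av{|g^\flat|}'\lesssim N^{-9/4}$. Hence $|U[\Pi g^\flat]|\le U[|g^\flat|]+1$. Suppose that $U[|g^\flat|]\ge j(C_0+1)$. Then the pairs can be split into $j$ groups with sums at least $1$. So the $j$th elementary symmetric polynomial in the numbers $|g^\flat(z_i,z_{i'})|$ is at least $1$.

The mean of this polynomial is a sum over graphs with $j$ edges. A spanning forest of such a graph has $e\ge\sqrt j$ edges and at most $2e$ vertices. Integrating along the forest bounds the mean by $C_jN^{-\sqrt j/4}$. Taking $j=101^2$ proves \eqref{eq:tail}.

Now $|V_t|\lesssim N^2$, and the derivative $\dot V_t$ along \eqref{eq:newton} satisfies $\|\dot V_t\|_{5/4}\lesssim N^3$. Moreover,
\[
 (|V_\theta|-x)_+\le(|X|-x)_++\int_{t_k}^\theta\ind_{|V_t|>x}|\dot V_t|\dd t.
\]
By H\"older's inequality, \eqref{eq:tail} and Lemma~\ref{lem:dom}, the sum of the right side over all windows is negligible. Only boundedly many windows are active at time $\theta$.
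\end{proof}

\subsection{Three-particle terms}

\begin{lemma}\label{lem:C}
The sum of $\ind_{t_k\le\theta}\int_{t_k}^\theta|\cC_t|\dd t$ over all windows is at most $C\sqrt T\Lambda$ plus a negligible variable.
\end{lemma}

\begin{proof}
\emph{Block $J$.} We have $\cC=\sum_{i\ne j}\Delta_{ij}\cdot\nabla_vh(z_i,z_j)$. By \eqref{eq:Delta} and \eqref{eq:g},
\[
 \|\cC\|_1\lesssim N^{2/3+\delta}\tau_J^2\Lambda\lesssim N^{-\delta}.
\]

\emph{Blocks $1\le l<J$.} The kernel $c=\bar K(x_1,x_3)\cdot\nabla_vh(z_1,z_2)$ has mean zero in $z_2$ and in $z_3$. After an integration by parts in $v_1$, its mean in $z_1$ is
\[
 c_0(z_2,z_3)=-\int\bar K(x_1,x_3)\cdot\psi(z_1)\,h(z_1,z_2)f(z_1)\dd z_1.
\]
Write $\cC=\cC_3+\cC_2$, corresponding to the centered kernels $c-c_0$ and $c_0$. Thus $\cC_2=\frac{N-2}{N-1}\sum_{j\ne j'}c_0(z_j,z_{j'})$. The integral of $|\bar K(x_1,x_3)|$ against $f$ in either variable is bounded. By Schur's test,
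\begin{equation}\label{eq:c0}
 \|c_0\|_2\lesssim\|h\|_2,\qquad\|c_0\|_{\op}\lesssim\|h\|_{\op},\qquad\|c_0\|_\infty\lesssim\|h\|_\infty.
\end{equation}
Hence $\|\cC_2\|_2\lesssim(\tau\Lambda)^{1/2}\lesssim N^{-\delta}$. Since $a\lesssim\tau$, interpolation in \eqref{eq:g} gives $\|\nabla_vg^a\|_{p_*}\lesssim N^{-1}\tau^{5/3}a^{-2/3}$. By \eqref{eq:vbe} and \eqref{eq:scales},
\[
 \|\cC_3\|_{p_*}\lesssim N^{3/p_*-1}\|\nabla_vh\|_{p_*}\lesssim N^\delta\tau^{(5-2\alpha_1)/3}\lesssim N^{-\delta}.
\]

\emph{Block $0$.} Here $\|\nabla_vh\|_\infty\lesssim N^{-1}r_1^{-2}\le N^{-9/10}$. Split the force that defines $\bar K$ at distance $N^{-2/3}$. For the inner part, condition on $z_i,z_{j'}$ and use that the sum over $j$ has independent centered terms. Its contribution to $\|\cC\|_1$ is at most $CN\cdot N^{-2/3}\cdot N^{1/2}\|\nabla_vh\|_\infty\lesssim N^{-1/15}$.

The outer part has $L^2$ norm $O(N^{1/3})$. Decompose its contribution as $\cC_3+\cC_2$, as above. Then $\|\cC_3\|_2\lesssim N^{1/2+1/3}\|\nabla_vh\|_\infty\lesssim N^{-1/15}$. By \eqref{eq:c0} and \eqref{eq:glz}, the term $\cC_2$ satisfies the tail bound \eqref{eq:tail}. Since $|\cC_2|\lesssim N^2$, the lemma follows.
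\end{proof}

\subsection{Two-particle terms}

Set $d=N^{-3/5}$ and $\varepsilon=N^{-1-\delta}$. For a relative position $y$ and a relative velocity $u$, define
\begin{equation}\label{eq:mu}
 w^2=|u|^2+\frac4{(N-1)|y|},\qquad
 \mu(y,u)=\frac{1+|u|}{N^2|y|^2(|y\times u|+\varepsilon)}\,\ind\{|y|\le d,\ |u|\ge N^{-\delta},\ w\le N^\delta\}.
\end{equation}
The total weight of close encounters is
\[
 \mathcal P=\sum_{i<j}\int_0^\theta\mu(x_i-x_j,v_i-v_j)\dd t.
\]

\begin{lemma}\label{lem:D}
Up to a negligible variable,
\[
 \int_0^\theta|\Sigma_<|\dd t+\sum_{\text{\rm windows}}\ind_{t_k\le\theta}\int_{t_k}^\theta|\cD_t|\dd t\lesssim T\Lambda+\mathcal P.
\]
\end{lemma}

\begin{proof}
\emph{Block $0$.} By \eqref{eq:var} with $p=5/4$,
\[
 \|\cD-\av\cD\|_{5/4}\lesssim N^{4/5}\|\nabla_vh\|_\infty\lesssim N^{-1/10}.
\]
Integrate by parts in $v$ and use that $h$ is symmetric and centered. This gives $\av\cD=-\frac N2\av{Sh}$. Since $|S|\lesssim\sum_{a'}q_{a'}(y)$, the bounds \eqref{eq:h} and \eqref{eq:schur} yield $\int_0^T|\av\cD|\dd t\lesssim T\Lambda$.

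\emph{A pointwise bound for $l\ge1$.} Let $\partial=y\cdot(\nabla_v-\nabla_{v'})$. By \eqref{eq:g},
\[
 \cD=\frac1{N-1}U\big[|y|^{-3}\partial g\big]
\]
up to a term with $L^1$ norm $O(\tau^2\Lambda)$. We claim that
\begin{equation}\label{eq:radial}
 |y|^{-3}|\partial g^a|\lesssim\frac1N\Big(\frac1{|y|^2}+\frac{\tau\,\ind_{a<|y|}}{a|y|}\Big)\int_t^{t+3\tau}q_a(y_s)\dd s.
\end{equation}
Indeed, with $\sigma=s-t$ we have $\partial y_s=2\sigma y+O(\sigma^2|y|)$ and $|\partial\Psi_s|\lesssim|y|$. On the support of $q_a(y_s)$, \eqref{eq:pair} gives $\sigma n\lesssim|y|+a$. If $a\ge|y|$, these bounds and \eqref{eq:Psi} prove \eqref{eq:radial}.

If $a<|y|$, substitute $y=y_s-\sigma u_s+O(\sigma^2n)$ in the term $2\sigma\chi\,(y\cdot\nabla)K_a(y_s)\cdot\Psi_s$. The part with $y_s$ is $O(\sigma nq_a)=O(|y|q_a)$. The part with $u_s$ equals $-2\sigma^2\chi\Psi_s\cdot\frac{\mathrm d}{\mathrm ds}K_a(y_s)$. We integrate it by parts in $s$. There is no boundary term, and the new integrand is again $O(\sigma nq_a)$. The two remainders in the expansions are
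\[
 O\big((\sigma^3n^2+\sigma^2|y|n)a^{-1}q_a\big)=O(\tau|y|^2a^{-1}q_a).
\]
This proves \eqref{eq:radial}.

Since $|y|^{-1}\ind_{a<|y|}\lesssim\sum_{a'\ge a}a'q_{a'}(y)$, \eqref{eq:schur} shows that the second term in \eqref{eq:radial} contributes $O(\tau_1\Lambda^2)$ in $L^1$ after time integration. It remains to bound $\int_0^\theta N^{-2}U[M_t]\dd t$, where
\[
 M_t=\frac1{|y|^2}\sum_{1/N<a\le r_1}\int_t^{t+3\tau_1}q_a(y_s)\dd s.
\]
By \eqref{eq:schur}, $\int_0^T\av{M_t}\dd t\lesssim T\Lambda$. We split $M_t$ into five parts.

\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \emph{The region $n\le2N^{-\delta}$.} By Lemma~\ref{lem:pair}, its time-integrated mean is $O(N^{-2\delta}\Lambda)$. We exclude this region from now on.

\item \emph{The region $|y|>d$, with scales $a\le N^{-0.63}$.} By \eqref{eq:schur}, the time-integrated mean is $O(N^{-0.03})$.

\item \emph{The region $|y|>d$, with scales $a>N^{-0.63}$.} By \eqref{eq:cross}, this part $M'$ satisfies $M'\lesssim N^{0.63+\delta}|y|^{-2}$. Hence $M'\lesssim N^{1.83+\delta}$ and $\av{M'}'\lesssim N^{0.63+\delta}$. By \eqref{eq:var}, the variance of $N^{-2}U[M']$ is $O(N^{-0.17+\delta}\av{M'})$. So this part contributes $O(T\Lambda)$ plus a negligible variable.

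\item \emph{The region $|y|\le d$, $w>N^\delta$.} Here either $|u|>N^\delta/2$ or $|y|\lesssim N^{-1-2\delta}$. Since $M_t\lesssim N|y|^{-2}|u|^{-1}$ and $f$ decays exponentially, the mean is $O(N^{-2\delta})$.

\item \emph{The region $|y|\le d$, $w\le N^\delta$.} Here $|u|\ge N^{-\delta}$ and $\sum_aq_a(y_s)\lesssim(|y_s|+1/N)^{-2}$. For $\sigma\le8d/|u|$, \eqref{eq:pair} gives $|y_s-y-\sigma u|\lesssim d^2/|u|=o(1/N)$. For larger $\sigma$ it gives $|y_s|\ge\sigma|u|/2$. Therefore
\[
 M_t\lesssim\frac1{|y|^2(|y\times u|+|u|/N)}\le N^2\mu(y,u).
\]
\end{enumerate}

\emph{The term $\Sigma_<$.} Since $\|K_<*\rho\|_\infty\lesssim1/N$, we have
\[
 |\Sigma_<|\lesssim1+N^{-1}U\big[|y|^{-2}\ind_{|y|\le2/N}\big].
\]
The regions in (a) and (d) contribute $O(N^{-2\delta})$ to the mean of the last term. Elsewhere on its support, $|y\times u|+\varepsilon\le3|u|/N$, so $N^{-1}|y|^{-2}\le3\mu$.
\end{proof}

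\section{Averaging over the field}\label{sec:field}

Consider window $k\ge0$ of block $l\ge1$. Write
\[
 \tau=\tau_l=2^{-m},\qquad r=r_l,\qquad\xi=\xi_{m,k},\qquad\lambda=\nu\tau^{2+H}.
\]
Let $\E_\xi$ denote integration over $\xi$ alone. This coefficient affects $B$ only on $(t_k,t_k+\tau)$. In particular, $Z(t_k)$, $f_{t_k}$ and the event $\{t_k\le\theta\}$ do not depend on it. By \eqref{eq:scales} and $H<1/4$,
\begin{equation}\label{eq:blur}
 N^2\lambda^2\tau\gtrsim N^{0.075-2\delta},\qquad
 (r/\lambda)^2\lesssim N^{2\delta}\tau^{2(\alpha_2-2-H)},\qquad2(\alpha_2-2-H)>\tfrac12.
\end{equation}

We shall use the following orthogonality twice. Let $G_k$ depend only on $Z(t_k)$ and on $B$ up to time $t_k+3\tau$, and set $\zeta_k=\ind_{t_k\le\theta}(G_k-\E_\xi G_k)$. If $k'\ge k+3$, then $\zeta_k$ does not depend on $\xi_{m,k'}$, so $\E\zeta_k\zeta_{k'}=0$. Hence
\begin{equation}\label{eq:orth}
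 \E\Big(\sum_k\zeta_k\Big)^2\le5\sum_k\E\big[\ind_{t_k\le\theta}\E_\xi G_k^2\big].
\end{equation}

\begin{proposition}\label{prop:X}
For each $l\ge1$, the sum of $\ind_{t_k\le\theta}X$ over the windows of block $l$ is small.
\end{proposition}

\begin{proof}
The windows $k=-2,-1$ are negligible, since $\|X\|_2^2\lesssim\tau\Lambda$. Fix $k\ge0$ and measure time from $t_k$.

\emph{An explicit approximation.} Define
\begin{equation}\label{eq:ytilde}
 \tilde y_s=y+su+u\times\int_0^s(s-s')B(s')\dd s'=y+su+u\times\omega(s)+\gamma(s)\,u\times\xi.
\end{equation}
Here $\omega$ does not depend on $\xi$, and $\gamma(s)=\nu\tau^H\int_0^s(s-s')\varphi(s'/\tau)\dd s'$. On $[\tau/2,3\tau]$ we have
\begin{equation}\label{eq:gamma}
 \gamma\asymp\lambda,\qquad|\gamma'|\lesssim\lambda/\tau,\qquad|\omega'|\lesssim\tau.
\end{equation}
Set
\[
 \tilde g^a=\frac{\ind_{r\le|u|\le N^\delta}}{N-1}\,\Psi\cdot\int\chi(s)K_a(\tilde y_s)\dd s,\qquad
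 \varpi_a=\frac{\min(1,|u|)}{Na^2}\int_\tau^{3\tau}\ind_{|\tilde y_s|\le3a}\dd s.
\]
Let $\tilde g$ be the sum of the $\tilde g^a$ over the block, and let $\tilde h=\Pi\tilde g$ and $\tilde X=U[\tilde h]$.

The component of $\tilde y_s$ along $u$ moves with speed $|u|$ and does not depend on $\xi$. The transverse component has density $O((\lambda|u|)^{-2})$ under $\E_\xi$. Consequently,
\begin{equation}\label{eq:varpi}
 \varpi_a\lesssim\frac1{Na},\qquad\int\varpi_a\dd x'\lesssim\min(1,|u|)\frac{\tau a}N,\qquad
 \E_\xi\varpi_a\lesssim\frac a{N\lambda^2|u|^2}.
\end{equation}

Suppose that $r\le|u|\le N^\delta$, and that $|y_s|\le2a$ or $|\tilde y_s|\le2a$ for some $s\le3\tau$. Then $|y|\lesssim\tau|u|+a$ and $n\lesssim|u|$. The accelerations of the two paths differ by $O(\tau|u|+a)$. Hence
\[
 |y_s-\tilde y_s|\lesssim N^\delta\tau^3+\tau^2a=o(a).
\]
With \eqref{eq:Psi}, we obtain in this range of $u$
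\[
 |\tilde g^a|\lesssim\varpi_a,\qquad|g^a-\tilde g^a|\lesssim\tau\varpi_a+N^\delta\tau^3a^{-1}\varpi_a.
\]
In particular, $\tilde g$ and $\tilde h$ satisfy \eqref{eq:h}.

We estimate $X-\tilde X$ by \eqref{eq:vbe}, using $N\|\varpi_a\|_2\lesssim\tau^{1/2}$ and $N^2\|\varpi_a\|_1\lesssim N\tau a$. The first error term contributes $O(\tau^{3/2}\Lambda)$ in $L^2$. The second contributes $O(N^\delta\tau^{7/2-\alpha_1})$ in $L^2$ if $l<J$, and $O(N^{1+\delta}\tau^4\Lambda)$ in $L^1$ if $l=J$.

The region $|u|>N^\delta$ has probability $O(\exp(-N^\delta/C))$. In the region $|u|<r$, we have $n\lesssim r$ on the support of $g^a$. This gives an extra factor $r^3$ in the second bound of \eqref{eq:g}, so the region contributes $O((\tau\Lambda r^3)^{1/2})$ in $L^2$. Altogether,
\begin{equation}\label{eq:model}
 \|X-\tilde X\|_1\lesssim\tau N^{-\delta}.
\end{equation}

\emph{The conditional mean.} From \eqref{eq:varpi},
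\begin{equation}\label{eq:absmean}
 \E_\xi|\tilde g|\lesssim\frac r{N\lambda^2|u|^2},\qquad
 \int(\E_\xi|\tilde g|)^2\dd x'\lesssim\frac{\tau r^2}{N^2\lambda^2|u|}.
\end{equation}
So the region $\lambda|u|<r$ contributes $O(\tau(r/\lambda)^4)$ to $N^2\|\E_\xi\tilde g\|_2^2$.

For $\lambda|u|\ge r$ we use oddness. Let $e=u/|u|$, and let $\pi$ be the density of $e\times\xi$ on $e^\perp$. It is $C^1$ with compact support. A change of variables gives
\[
 \E_\xi\int\chi K_a(\tilde y_s)\dd s=\frac1{|u|}\int_{\R^3}K_a(\eta)\Phi(\eta)\dd\eta,\qquad
 \Phi(\eta)=\frac{\chi(s)}{\gamma(s)^2|u|^2}\,
 \pi\Big(\frac{\eta_\perp-y_\perp-u\times\omega(s)}{\gamma(s)|u|}\Big),
\]
where $s=(\eta-y)\cdot e/|u|$. By \eqref{eq:gamma}, $|\nabla\Phi|\lesssim(\lambda|u|)^{-3}$. Since $K_a$ is odd and $\int|\eta||K_a|\lesssim a^2$, we get
\[
 |\E_\xi\tilde g|\lesssim\frac{r^2}{N(\lambda|u|)^3}.
\]
At fixed $u$, this function vanishes unless $y$ lies in a tube of length $O(\tau|u|)$ and radius $O(\lambda|u|)$. Integrating its square in $y$, and then over $r/\lambda\le|u|\le N^\delta$, we find
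\begin{equation}\label{eq:mean}
 \|\E_\xi\tilde X\|_2\lesssim N\|\E_\xi\tilde g\|_2\lesssim(\tau\Lambda)^{1/2}(r/\lambda)^2\lesssim\tau N^{-\delta}.
\end{equation}
The last step uses \eqref{eq:blur}.

\emph{The conditional second moment.} Write $\tilde X^2=U[\tilde h^2]+W$, where $W$ collects the products over two different pairs. Let $Q=\E_\xi\tilde g^2$. By \eqref{eq:h}, $\E_\xi U[\tilde h^2]\le2U[Q]+C\tau$. By \eqref{eq:varpi},
\[
 Q\lesssim\frac\Lambda{N^2\lambda^2|u|^2},\qquad\int Q\dd x'\lesssim\min(1,|u|)\frac{\tau\Lambda}{N^2}.
\]
Thus $\av{U[Q]}\lesssim\tau\Lambda$. By \eqref{eq:var} and \eqref{eq:blur}, the variance of $U[Q]$ is at most
\[
 C\Lambda^2\Big(\frac\tau{N^2\lambda^2}+\frac{\tau^2}N\Big)\lesssim\tau^2N^{-2\delta}.
\]

Let $\xi'$ be an independent copy of $\xi$, and let $\hat h$ and $\hat W$ be the corresponding versions of $\tilde h$ and $W$. Then $\|\E_\xi W\|_2^2=\E_\xi\E_{\xi'}\av{W\hat W}$. Expand $\av{W\hat W}$ over multigraphs with four edges. Since the kernels are centered, no vertex can have degree one. No edge has multiplicity above two. The following cases remain.
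\begin{itemize}[leftmargin=*]
\item Two adjacent double edges, or a triangle with one double edge. By Cauchy--Schwarz and \eqref{eq:h}, these contribute $O(N^3(\tau\Lambda/N^2)^2)=O(\tau^2\Lambda^2/N)$.
\item A cycle of length four. This is a trace of four operators. We bound two in operator norm and two in Hilbert--Schmidt norm, and obtain $O(\tau^2r^2\cdot\tau\Lambda)$.
\item Two disjoint double edges. These contribute at most $CN^4\av{\tilde h\hat h}^2\lesssim\tau\Lambda N^2\av{|\tilde h\hat h|}$. By \eqref{eq:absmean} and \eqref{eq:h}, the average over $\xi,\xi'$ is $O(\tau\Lambda(\tau(r/\lambda)^2+\tau^2r^2))$.
\end{itemize}
All three bounds are $O(\tau^2N^{-2\delta})$. Hence $\E_\xi\tilde X^2$ is at most $C\tau\Lambda$ plus a function with $L^1$ norm $O(\tau N^{-\delta})$. Lemma~\ref{lem:dom} now gives
\[
 \E\big[\ind_{t_k\le\theta}\E_\xi\tilde X^2\big]\lesssim\tau\Lambda.
\]

There are $O(1/\tau)$ windows. By \eqref{eq:model}, \eqref{eq:mean} and Lemma~\ref{lem:dom}, replacing each $X$ by $\tilde X-\E_\xi\tilde X$ changes the sum by a negligible variable. By \eqref{eq:orth}, the new sum has second moment $O(\Lambda)$.
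\end{proof}

\section{Close encounters}\label{sec:close}

In this section $\tau=\tau_J\asymp N^{-0.35}$ and $t_k=k\tau$. The symbols $y(t)$ and $u(t)$ now refer to a pair $(i,j)$ of the particle system. They satisfy
\begin{equation}\label{eq:rel}
 \dot y=u,\qquad\dot u=\frac2{N-1}\frac y{|y|^3}+u\times B+\mathcal F,\qquad
 |\mathcal F|\le C|y|+D_{ij},\qquad D_{ij}=|\Delta_{ij}|+|\Delta_{ji}|.
\end{equation}

\subsection{The angular momentum of a pair}

Extend $B$ by zero outside $[0,1]$. For a state $(y,u)$ at time $t$, put $s_c=-y\cdot u/|u|^2$, with $s_c=0$ if $u=0$. The predicted angular momentum at closest approach is
\[
 \tilde L=y\times u+u\times\Big(u\times\int_0^{s_c}(s-s_c)B(t+s)\dd s\Big).
\]
Define the kernels
\begin{align*}
 P^\sharp_t&=\frac{N^\delta}{N^2(|\tilde L|+\varepsilon)^2}\,\ind\{|y|\le\tau N^{2\delta}\},\\
 P_t&=\frac{(1+|u|)\min(N|u|,1/|\tilde L|)}{N^2(|\tilde L|+\varepsilon)}\,
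 \ind\{\tfrac\tau2\le s_c\le3\tau,\ |\tilde L|\le1,\ \tfrac12N^{-\delta}\le|u|\le2N^\delta\}.
\end{align*}

\begin{lemma}\label{lem:kepler}
Let $t\le t'\le t+2\tau$, and suppose that $\int_t^{t'}D_{ij}\le N^{-2/3}$. Then, with the kernels evaluated at $(y(t),u(t))$,
\[
 \int_t^{t'}\mu(y,u)\dd s\lesssim P_t^\sharp,\qquad
 \int_t^{t'}\ind_{s\ge t+\tau}\,\mu(y,u)\dd s\lesssim P_t.
\]
\end{lemma}

\begin{proof}
We shift time so that $t=0$. We may assume that $\mu\ne0$ at some time, where necessarily $|y|\le d$ and $N^{-\delta}\le w\le N^\delta$. By \eqref{eq:rel} and \eqref{eq:mu}, $|\dot w|\le|\mathcal F|$. A continuity argument shows that on the whole interval $w$ is constant up to a factor $1+o(1)$, and
\[
 |y|\lesssim\tau w,\qquad\int|\mathcal F|\le2N^{-2/3}.
\]
From now on $w$ denotes the initial value.

\emph{The passage.} Let $b=\min|y|$ be attained at time $s_b$. Since the force is repulsive,
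\[
 \frac{\mathrm d}{\mathrm ds}(y\cdot u)=|u|^2+\frac2{(N-1)|y|}+y\cdot(u\times B)+y\cdot\mathcal F\ge\frac{w^2}4-|y||\mathcal F|.
\]
Integrate twice from $s_b$, in either direction, and use $|y(s)|\le b+2w|s-s_b|$ in the last term. Since $N^{-2/3}=o(w)$, we get
\begin{equation}\label{eq:convex}
 |y(s)|^2\gtrsim b^2+w^2(s-s_b)^2.
\end{equation}
Let $L=y\times u$. Then $b\gtrsim1/(Nw^2)$ and $b\gtrsim|L(s_b)|/w$. Hence
\begin{equation}\label{eq:passage}
 \int\frac{\mathrm ds}{|y|^2}\lesssim\frac1{bw}\lesssim\min\Big(Nw,\frac1{|L(s_b)|}\Big).
\end{equation}
By \eqref{eq:convex}, all times with $|y|\le d$ lie within $O(d/w)$ of $s_b$. The mutual force exerts no torque, so
\begin{equation}\label{eq:torque}
 \dot L=y\times(u\times B)+y\times\mathcal F.
\end{equation}
Thus $L$ varies by $O(d^2+dN^{-2/3})=o(\varepsilon)$ between any two such times.

\emph{The approach.} Let $s_e$ be the first time with $|y|\le d$, and write $(y_0,u_0)$ for the initial state. We claim that
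\begin{equation}\label{eq:Lclaim}
 |L(s_e)-\tilde L|\le\tfrac12|L(s_e)|+o(\varepsilon).
\end{equation}
If $s_e=0$, the left side is $O(|u_0|^2s_c^2)=O(d^2)$.

Suppose that $s_e>0$. On $[0,s_e]$ we have $|y|\ge d$, so $|u|=w(1+o(1))$. By \eqref{eq:convex}, the impulse of the mutual force on this interval is $O(1/(Ndw))=O(\tau w)$. Therefore
\[
 |u(s)-u_0|\lesssim\tau w,\qquad|y(s)-y_0-su_0|\lesssim\tau^2w\le d.
\]
In particular, $|s_e-s_c|\lesssim d/w$. By \eqref{eq:torque}, $|L(0)|\le|L(s_e)|+C\tau^2w^2$. The part of $y_0$ transverse to $u_0$ has length $|L(0)|/|u_0|$, so
\[
 y(s)=(s-s_c)u_0+O\big(|L(s_e)|/w+\tau^2w\big).
\]
Insert these expansions in \eqref{eq:torque} and integrate over $[0,s_e]$. Replacing the endpoint $s_e$ by $s_c$ costs $O(d^2)$. We obtain
\[
 |L(s_e)-\tilde L|\lesssim\tau|L(s_e)|+\tau^3w^2+\tau wN^{-2/3}+d^2.
\]
The last three terms are $O(N^{-1-1/60+2\delta})=o(\varepsilon)$. This proves \eqref{eq:Lclaim}.

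It follows that $|L|+\varepsilon\asymp|\tilde L|+\varepsilon$ whenever $|y|\le d$. Since $\varepsilon\lesssim1/(Nw)$, \eqref{eq:passage} gives
\[
 \int\mu\dd s\lesssim\frac{(1+w)\min(Nw,1/|\tilde L|)}{N^2(|\tilde L|+\varepsilon)}.
\]
The right side is $O(P^\sharp)$, because $|y_0|\lesssim\tau w$. If $\mu\ne0$ at a time $s\ge\tau$, then $s_e\ge\tau-Cd/w>0$. In that case $s_c\in[\tau/2,3\tau]$, $|u_0|=w(1+o(1))$ and $|\tilde L|\lesssim dw+\varepsilon$. The right side is then $O(P)$.
\end{proof}

\subsection{The total weight of encounters}

\begin{proposition}\label{prop:P}
The variable $\mathcal P$ is at most $CT\Lambda$ plus a small variable.
\end{proposition}

\begin{proof}
\emph{Reduction to the predicted weights.} Divide $[0,\theta]$ into pieces using the interval $[0,\tau]$, with reference time $0$, and the intervals $[t_k+\tau,t_k+2\tau]$, $k\ge0$, with reference times $t_k$. Fix a pair and a piece with reference time $t_*$. Lemma~\ref{lem:kepler} bounds the integral of $\mu$ over the times $s$ with $\int_{t_*}^sD_{ij}\le N^{-2/3}$. Every other time $s$ satisfies
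\[
 1=N^{2/3}\int_{t_*}^sD_{ij}(t)\,\ind\Big\{\int_t^sD_{ij}\le N^{-2/3}\Big\}\dd t.
\]
Multiply this identity by $\mu$, exchange the integrals, and apply Lemma~\ref{lem:kepler} from time $t$. With $Y_k=U[P_{t_k}](Z(t_k))$, we obtain
\begin{equation}\label{eq:Psplit}
 \mathcal P\lesssim U[P_0^\sharp](Z(0))+N^{2/3}\int_0^\theta\sum_{i<j}D_{ij}P_t^\sharp(z_i,z_j)\dd t+\sum_{k\ge0}\ind_{t_k\le\theta}Y_k.
\end{equation}

For fixed $u$ and $s_c$, the map $y_\perp\mapsto\tilde L$ is an affine bijection of $u^\perp$ that multiplies area by $|u|^2$. Hence $\mathrm dy=|u|^{-1}\mathrm ds_c\,\mathrm d\tilde L$. Using the exponential decay of $f$, we find
\begin{equation}\label{eq:Pmeans}
 \av{P^\sharp}\lesssim\frac{\tau N^{4\delta}}{N^2},\qquad
 \av P'\lesssim\frac{\tau\Lambda}{N^2},\qquad\av{P^2}\lesssim\frac{\tau\Lambda}{N^2},\qquad P\lesssim N^{3\delta}.
\end{equation}
For the third bound we replace the minimum in $P$ by $N|u|$. The first term in \eqref{eq:Psplit} is therefore negligible. So is the second, because by \eqref{eq:Delta} the mean of its integrand, including the factor $N^{2/3}$, is at most
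\[
 CN^{2/3}\cdot N^{-1/3+\delta}\cdot\tau N^{4\delta}\lesssim N^{-1/60+5\delta}.
\]

\emph{Averaging over the field.} Use the coefficient $\xi$ and the notation of Section~\ref{sec:field}, with $l=J$. It enters $\tilde L$ through the term $-\gamma(s_c)\,u\times(u\times\xi)$. By \eqref{eq:gamma}, for $\tau/2\le s_c\le3\tau$ the vector $\tilde L$ has density $O(\lambda^{-2}|u|^{-4})$ on $u^\perp$. Thus $Q=\E_\xi(P+P^2)$ satisfies
\[
 Q\lesssim\frac{N^{8\delta}}{N^2\lambda^2},\qquad\av Q\lesssim\frac{\tau\Lambda}{N^2},\qquad\av Q'\lesssim\frac{N^{3\delta}\tau\Lambda}{N^2}.
\]
By \eqref{eq:var} and \eqref{eq:blur}, $U[Q]$ is at most $C\tau\Lambda$ plus a function with $L^2$ norm $O(\tau N^{-\delta})$. Since $\E_\xi Y_k\le U[Q]$, Lemma~\ref{lem:dom} shows that $\sum_k\ind_{t_k\le\theta}\E_\xi Y_k$ is at most $CT\Lambda$ plus a negligible variable.

Finally, $Y_k^2$ is $U[P^2]$ plus a sum over two different pairs. By \eqref{eq:Pmeans}, the latter sum has $L^1$ norm $O(\tau^2\Lambda^2)$. Hence $\E[\ind_{t_k\le\theta}\E_\xi Y_k^2]\lesssim\tau\Lambda$. By \eqref{eq:orth}, the variable $\sum_k\ind_{t_k\le\theta}(Y_k-\E_\xi Y_k)$ has second moment $O(\Lambda)$.
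\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Insert Lemmas~\ref{lem:V}, \ref{lem:C} and~\ref{lem:D} and Propositions~\ref{prop:X} and~\ref{prop:P} into \eqref{eq:decomp}. This gives
\[
 R_\theta\le\frac\delta8\Lambda+C_*\sqrt T\Lambda+W,
\]
where $W$ is small and $C_*$ does not depend on $T$. Choose $T$ so that $C_*\sqrt T\le\delta/8$. Let
\[
 \mathcal A=\Big\{\sup_{t\le T}R_t<\frac\delta2\Lambda\Big\},\qquad\eta_N=\Pp(\mathcal A^c\mid B).
\]
Since $R$ is continuous, $R_\theta=\delta\Lambda/2$ on $\mathcal A^c$. By \eqref{eq:small},
\begin{equation}\label{eq:eta}
 \E\eta_N=\Pp(\mathcal A^c)\lesssim1/\Lambda.
\end{equation}

Fix $B$ with $\eta_N\le1/2$. By Lemma~\ref{lem:dom}, the law of $Z(t)$ conditioned on $\mathcal A$ has a symmetric density bounded by $2N^{\delta/2}f_t^{\otimes N}$. Its entropy relative to $f_t^{\otimes N}$ is therefore at most $\Lambda$. By superadditivity, its $k$-particle marginal has relative entropy at most $2k\Lambda/N$. Pinsker's inequality gives
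\begin{equation}\label{eq:quenched}
 \sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}\le4\eta_N+2\sqrt{k\Lambda/N}.
\end{equation}
This bound is trivial when $\eta_N>1/2$. Taking expectations proves \eqref{eq:main}.

By Hoeffding's inequality, the event in \eqref{eq:emp} has probability at most $2/N$ under $f_t^{\otimes N}$. Lemma~\ref{lem:dom} and \eqref{eq:eta} then give \eqref{eq:emp}. The finitely many small values of $N$ are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
The condition $\nu\ge N^{-\delta}$ holds for all large $N$. Let $\mathcal N=\{N\ge2:\eta_N\le(\log N)^{-1/2}\}$. By \eqref{eq:eta} and Markov's inequality, $\sum_{N\ge2,\,N\notin\mathcal N}1/(N\log N)$ has finite expectation. So it is almost surely finite. By Kronecker's lemma, $\mathcal N$ has logarithmic density one. Now use \eqref{eq:quenched}. The last assertion follows by letting $\nu\to0$, since $T$ does not depend on $\nu$.
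\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vp}]
By Proposition~\ref{prop:vlasov}, $\|f_t^{\otimes k}-\bar f_t^{\otimes k}\|_1\lesssim k\nu$. Combine this with \eqref{eq:main}.
\end{proof}

\appendix

\section{The limiting equation}\label{app}

\begin{proposition}\label{prop:vlasov}
Let $f_0$ satisfy Assumption~\ref{ass}, and let $B$ be continuous with $\|B\|_\infty\le A'$. There are $T_0\in(0,1]$ and $C$, depending only on $A$ and $A'$, such that \eqref{eq:vlasov} has a classical solution on $[0,T_0]$ with
\[
 \|E_t\|_{C_b^2}\le C,\qquad|\nabla\log f_t|+|\nabla^2\log f_t|\le C,\qquad f_t(z)\le Ce^{-|z|/C}.
\]
It is unique in this class, and $f_t$ depends only on the restriction of $B$ to $[0,t]$. The solutions for two fields satisfy $\|f_t-f_t'\|_1\le C\|B-B'\|_\infty$.
\end{proposition}

\begin{proof}
Consider continuous fields $E$ with $\sup_t\|E_t\|_{W^{2,\infty}}\le C_1$. They form a complete metric space for the uniform distance. The flow $\Theta$ of $(v,E+v\times B)$ preserves volume. If $T_0$ is small in terms of $C_1$ and $A'$, then
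\[
 |D\Theta-\mathrm{Id}|+|D^2\Theta|\le\tfrac12,\qquad|\Theta z-z|\le\tfrac12|z|+1.
\]
So $f_t=f_0\circ\Theta_{0,t}$ satisfies the stated bounds, with a constant depending only on $A$. In particular, $|\nabla^jf_t|\le Cf_t$ for $j\le2$. Since $K\in L^1+L^\infty$, the new field $K*\rho_t$ is bounded in $W^{2,\infty}$ by a constant depending only on $A$. We take $C_1$ to be this constant.

For two pairs $(E,B)$ and $(E',B')$, Gronwall's inequality gives
\[
 |\Theta z-\Theta'z|\le CT_0\big(\|E-E'\|_\infty+(1+|z|)\|B-B'\|_\infty\big).
\]
We have $|f-f'|\le(f+f')|\log f-\log f'|$, and $\log f_0$ is Lipschitz. It follows that
\[
 \|f_t-f_t'\|_1+\|K*(\rho_t-\rho_t')\|_\infty\le CT_0\big(\|E-E'\|_\infty+\|B-B'\|_\infty\big).
\]
For small $T_0$, the map $E\mapsto K*\rho$ is therefore a contraction. Its fixed point gives the solution. The same estimate on $[0,t]$ gives uniqueness, the dependence on $B|_{[0,t]}$ only, and the Lipschitz bound. Finally, $\nabla^2E=K*\nabla^2\rho$ is continuous in $x$, so $\Theta$ and $\log f$ are $C^2$ in $z$.
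\end{proof}

\end{document}
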